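# From Curves to Faithful Quantum Representations of Braid Groups

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the $R$-matrix of a non-trivial finite-dimensional irreducible module $V$ of a quantum group defines a faithful action of the braid group on $V^{\otimes n}$ for every $n$. The only possible exceptions are certain multiples of the first fundamental weight in types $A$, $C$ and $G_2$, and their duals. For example, the four-dimensional module of $U_t(\mathfrak{sp}_4)$ gives a single $16\times16$ matrix that is faithful on all braid groups.

We then prove Nge's conjecture that certain explicit elements of a Heisenberg algebra define a braid group action on Fock space. In types $A$ and $B$ this action is already faithful in degree four.

## 1. Background and Outline

Khovanov and Seidel [KS] used graded intersection numbers of curves to prove that the braid group $\mathrm{Br}_n$ acts faithfully on complexes over a zigzag algebra. Nge's thesis [Nge] extends this to type $B$. Faithfulness is lost on Grothendieck groups, since the Burau representation has a kernel for $n\ge5$ [Bi1]. The last chapter of the thesis moves to a larger linear representation, the Fock space, with the Jones polynomial in view. This leads to a question raised by Jones for the Hecke algebra [Jo]: are the linear representations behind quantum link invariants faithful? By a theorem of Ito [It], a kernel would produce a non-trivial knot with trivial invariant.

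Bar-Natan [BN] showed that all representations of all $\mathfrak{gl}_N$, taken together, separate braids. Bigelow [Bi2] and Krammer [Kr] proved faithfulness of Lawrence's two-parameter representation [La]. It occurs in the generic BMW algebra [Zi] and in tensor powers of a generic Verma module [JK]. Their proofs need the second parameter to be transcendental over the first. A finite-dimensional module ties the two parameters together, and to our knowledge no such module was known to be faithful for all $n$.

We number fundamental weights as in Bourbaki and write $\operatorname{ord}_2$ for the $2$-adic valuation.

**Theorem A** (= Theorem 5.1). *Let $\mathfrak g$ be a complex simple Lie algebra and $\lambda\ne0$ a dominant integral weight. Let $V(\lambda)$ be the irreducible $U_t(\mathfrak g)$-module of highest weight $\lambda$, with $t$ an indeterminate. Suppose that $(\mathfrak g,\lambda)$ is none of the following:*

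1. *type $A_k$, with $\lambda=m\omega_1$ or $m\omega_k$;*
2. *type $C_k$, with $\lambda=m\omega_1$ and $\operatorname{ord}_2(k-1)>\operatorname{ord}_2(m)$;*
3. *type $G_2$, with $\lambda=m\omega_1$ and $m$ odd.*

*Then the $R$-matrix representation of $\mathrm{Br}_n$ on $V(\lambda)^{\otimes n}$ is faithful for every $n\geq 2$.*

This covers the vector representations of $\mathfrak{sp}_4$ and of $\mathfrak{so}_N$ for $N\ge5$, the modules $\Lambda^k\mathbb C^N$ for $2\le k\le N-2$, and every adjoint representation in rank at least two. We do not decide the three excluded families. The first contains Jones's original question, for which we obtain the following.

**Corollary B** (= Corollary 5.3). *Doubling each strand embeds $\mathrm{Br}_n$ in the group of units of the Hecke algebra $H_{2n}(t)$.*

**Theorem C** (= Theorems 6.1 and 6.2). *The operators $\varsigma_i$ of [Nge, §3.5] satisfy the braid relations on the Fock space of any finite simple graph. In type $A$, and by folding in type $B$, the action on the degree four subspace is faithful.*

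The new geometric input is Lemma 2.1, which refines the key lemma of [Bi2]. Bigelow shows that the terms of his intersection pairing which are largest in a lexicographic order cannot cancel. We show the same for every ordering by positive weights. We then find positive weights inside almost every quantum representation.

### Outline of the paper

Section 2 concerns curves in the plane. Section 3 turns their intersection numbers into matrix coefficients of a homological representation. Section 4 locates that representation inside $V(\lambda)^{\otimes n}$. Section 5 proves Theorem A, and Section 6 treats the Fock space.

## 2. Curves and Graded Intersection Numbers

### 2.1. Normal form and local indices

Fix $n\ge3$ marked points $z_1,\dots,z_n\in\mathbb C\setminus\mathbb R$. We regard $\mathrm{Br}_n$ as the compactly supported mapping class group of the marked plane. A *curve* is a smooth embedded oriented arc $T$ that joins two marked points and whose interior $T^\circ$ avoids them.

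A curve is in *normal form* if two conditions hold:

- it meets $\mathbb R$ in finitely many points and is vertical near each;
- every subarc between consecutive crossings, closed up along $\mathbb R$, encloses a marked point.

Removing empty bigons brings any curve into normal form.

Let $T$ be in normal form, with crossings $x_1,\dots,x_r$. Push $T^\circ$ slightly to the left to obtain a parallel curve $T'$, with crossings $y_1,\dots,y_r$ and $|x_i-y_i|=\delta$. We take $T'$ so close that the closed $\delta$-disc about $x_i$ contains no marked point and meets $T'$ only in $y_i$, and likewise with the two curves exchanged. There are three local indices.

- The sign $\epsilon_i=\pm1$ is the direction in which $T$ crosses $\mathbb R$ at $x_i$.
- Choose continuous branches of $\arg\prod_a(x-z_a)$ on $T^\circ$ and on $\mathbb R$. Let $2\pi a_i$ be the first minus the second at $x_i$. The neighbouring branch on $T'$ gives the same integer at $y_i$.
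- Choose a continuous branch $\theta(x,y)$ of $\arg(y-x)$ on $T^\circ\times T'^\circ$. Put $b_{ij}=\theta(x_i,y_j)/\pi\in\mathbb Z$.

The tangent of $T$ turns through $\pi(b_{jj}-b_{ii})$ between $x_i$ and $x_j$. In particular $\epsilon_i\epsilon_j=(-1)^{b_{ii}+b_{jj}}$.

The *graded intersection number* of $T$ is
$$I(T;q_1,q_2,\tau)=\sum_{i,j=1}^r\epsilon_i\epsilon_j\,q_1^{a_i}q_2^{a_j}\tau^{b_{ij}} .$$
It is defined up to a monomial. For $q_1=q_2$ it is, up to sign conventions, the noodle–fork pairing of [Bi2].

### 2.2. The dominant terms

**Lemma 2.1.** *If $b_{ij}>b_{ii}$, there is an index $k$ with $a_k>a_i$ and $b_{kk}\ge b_{ij}$. If $b_{ij}>b_{jj}$, there is an index $k$ with $a_k>a_j$ and $b_{kk}\ge b_{ij}$.*

*Proof.* The two statements are symmetric, so we prove the first. Follow $T'$ from $y_i$ towards $y_j$, and stop at the first point $y_k$ where $\theta(x_i,\cdot)=\pi b_{ij}$. Call this subarc $\gamma$.

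Use the coordinate $w=\log(y-x_i)$, with $\operatorname{Im}w=\theta(x_i,y)$ along $\gamma$. Then $\gamma$ lifts to an embedded arc in the quadrant
$$\{\operatorname{Re}w\ge\log\delta,\ \operatorname{Im}w\le\pi b_{ij}\}.$$
The lift starts on the left side at height $\pi b_{ii}$, ends on the top side, and otherwise lies in the interior. It therefore cuts off a disc $D$ containing the corner, and it runs anticlockwise along $\partial D$.

The image of $\partial D$ in the $y$-plane consists of $\gamma$, a segment of $\mathbb R$, and a path on the $\delta$-circle about $x_i$. In the complement of the marked points, this loop is homotopic to $\gamma$ closed up along $\mathbb R$. By the argument principle, $a_k-a_i$ is the number of points of $D$ that map to marked points.

If this number were zero, the loop would be null-homotopic. But the fundamental group of the punctured plane is the free product of those of the two punctured half-planes. By normal form, our loop is a non-empty alternating product of non-trivial elements of the two factors. Hence $a_k>a_i$.

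Next apply the theorem of turning tangents to $D$. The exterior angles at the corner and at the end of the lift are both $\pi/2$. At its start the lift is tangent to the left side, so the exterior angle there is $0$ or $\pi$. The tangent of the lift therefore turns through $\pi$ or $0$. Passing to the $y$-plane adds the change in $\operatorname{Im}w$, which is $\pi(b_{ij}-b_{ii})$. Thus $b_{kk}-b_{ii}\ge b_{ij}-b_{ii}$. Q.E.D.

Let $l_1,l_2>0>c$ be real numbers. We call them *admissible* in each of three cases:

- **(N)** with no further condition;
- **(S)** when $l_1=l_2$;
- **(A)** when $l_1=l_2$ and $c/l_1$ is rational with $\operatorname{ord}_2(c/l_1)\le1$.

The letters stand for non-symmetric, symmetric and antisymmetric, and the case is part of the data. Put $\star=+$ in cases (N) and (S), and $\star=-$ in case (A).

**Proposition 2.2.** *Let the data be admissible, and let $T$ be in normal form with $r>0$ crossings. Then*
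$$I(T;u^{2l_1},u^{2l_2},\star\, u^{-c})\ne0$$
*as a sum of real powers of $u$.*

*Proof.* The term $(i,j)$ has degree $d(i,j)=2l_1a_i+2l_2a_j+|c|\,b_{ij}$. Let $(i,j)$ maximise $d$, and suppose that $a_i\ge a_j$; the other case is symmetric.

If $b_{ij}>b_{ii}$, Lemma 2.1 gives $d(k,k)>d(i,j)$, which is impossible. So $b_{ij}\le b_{ii}$, and $d(i,j)\le d(i,i)$. Equality must hold, so $a_i=a_j$ and $b_{ij}=b_{ii}$. Since now $a_j\ge a_i$, the symmetric argument gives $b_{ij}=b_{jj}$. Hence $\epsilon_i\epsilon_j=1$.

In cases (N) and (S), every term of top degree therefore has coefficient $+1$. In case (A) it has coefficient $(-1)^{b_{ii}}$. For two such terms $(i,j)$ and $(i',j')$ we have
$$4l_1(a_i-a_{i'})=c\,(b_{ii}-b_{i'i'}).$$
As $\operatorname{ord}_2(c/4l_1)<0$, the difference $b_{ii}-b_{i'i'}$ is even. So the top terms have a common sign in every case. Q.E.D.

## 3. Homological Representations

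### 3.1. Homology of pairs of points

Fix admissible data and a small $\hbar>0$. On
$$X=\{(x,y)\in(\mathbb C\setminus\{z_1,\dots,z_n\})^2:x\ne y\}$$
consider the multivalued function
$$\Phi=(y-x)^{\hbar c}\prod_{a=1}^n(x-z_a)^{-\hbar l_1}(y-z_a)^{-\hbar l_2}.$$
Let $\mathcal L$ be the local system spanned by its branches, and put $H=H_2(X;\mathcal L)$. Moving the marked points gives an action of $\mathrm{Br}_n$ on $H$. Up to scalars, it is the action of mapping classes.

Set
$$u=e^{-\pi\sqrt{-1}\,\hbar},\qquad q_1=u^{2l_1},\qquad q_2=u^{2l_2},\qquad\tau=u^{-c}.$$
For small $\hbar>0$, none of $q_1$, $q_2$ and $q_1q_2\tau^2$ equals $1$.

If $l_1=l_2$, the exchange $s(x,y)=(y,x)$ acts on $\mathcal L$ by composition of functions, and it commutes with braids. Put $H^\pm=\ker(s_*\pm1)$. Let $\bar H$ denote $H$, $H^+$ or $H^-$ in cases (N), (S) and (A) respectively.

### 3.2. Relating curves and homology

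**Proposition 3.1.** *A pure braid that acts on $\bar H$ by a scalar for all small $\hbar>0$ is central.*

*Proof.* Place $z_1,z_2$ in the upper half-plane and the other marked points in the lower one. Let $\nu_a\subset\nu_a'$ be small concentric open discs about $z_a$, with $\nu'_a$ slightly larger. Let $X_0\subset X$ be the set where $x$ or $y$ lies in some $\nu_a$.

Cover $X_0$ by the open sets
$$X_0\cap\{x,y\in\nu'_a\},\qquad\{x\in\nu_a,\ y\notin\bar\nu_a\},\qquad\{y\in\nu_a,\ x\notin\bar\nu_a\}.$$
Each of these sets, and each non-empty intersection of them, is a product $S^1\times Y$. The monodromy along $S^1$ is $q_1q_2\tau^2$, $q_1$ or $q_2$. By the Künneth and Mayer–Vietoris theorems, $H_*(X_0;\mathcal L)=0$. Hence $H=H_2(X,X_0;\mathcal L)$.

For a curve $T$, the square $T^\circ\times T'^\circ$ with a branch of $\Phi$ therefore defines a class $[T]\in H$.

The surfaces $\{x<y\}$ and $\{x>y\}$ in $\mathbb R^2$ are closed in $X$ and miss $X_0$. Orient both by $dx\wedge dy$. Trivialise $\mathcal L$ on them by
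$$|y-x|^{\hbar c}\prod_a(x-z_a)^{-\hbar l_1}(y-z_a)^{-\hbar l_2},$$
using the same branches on $\mathbb R$ for $x$ and for $y$. Intersection with the two surfaces gives functionals $\ell_<$ and $\ell_>$ on $H$. Put $\ell_\pm=\ell_<\pm\ell_>$.

Let $T$ be in normal form. Its square meets $\mathbb R^2$ at the points $(x_i,y_j)$, with sign $\epsilon_i\epsilon_j$ up to a common sign. The ratio of the two branches there is $q_1^{a_i}q_2^{a_j}\tau^{b_{ij}}$, and $x_i<y_j$ exactly when $b_{ij}$ is even. Thus, up to a non-zero scalar,
$$\ell_\pm[T]=I(T;q_1,q_2,\pm\tau).\tag{3.1}$$
If $l_1=l_2$, the exchange $s$ preserves the orientation of $X$ and the trivialisation, and it reverses the orientation of $\mathbb R^2$. So $\ell_\pm\circ s_*=\mp\ell_\pm$, and $\ell_\pm$ vanishes on $H^\mp$. In all three cases, then, $\ell_\star$ factors through the projection onto $\bar H$.

Now let $g$ be as in the statement, and let $T_0$ be the segment from $z_1$ to $z_2$. Represent $g$ by a diffeomorphism that is the identity near the marked points, with $T=g(T_0)$ in normal form. Since $T_0$ misses $\mathbb R$, we have $\ell_\star[T_0]=0$. Since $g$ is scalar on $\bar H$, we also have $\ell_\star[T]=0$, for all small $\hbar$.

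By (3.1) and Proposition 2.2, $T$ has no crossings. It lies in the upper half-plane, so it is isotopic to $T_0$. Hence $g$ commutes with the half twist along $T_0$. The same applies to every conjugate of $g$, and the conjugates of this half twist generate $\mathrm{Br}_n$. Q.E.D.

### 3.3. The differential equation

Let $M$ be the vector space with basis $p_{ab}$, for $1\le a\ne b\le n$. Define operators $A_{ab}=A_{ba}$ on $M$ by
$$\begin{aligned}
A_{ab}\,p_{ab}&=(c-l_1-l_2)p_{ab}-l_1\sum_{d\ne b}p_{db}-l_2\sum_{d\ne a}p_{ad},\\
A_{ab}\,p_{ad}&=l_1(p_{bd}-p_{ad}),\qquad A_{ab}\,p_{da}=l_2(p_{db}-p_{da}),\qquad A_{ab}\,p_{de}=0,
\end{aligned}\tag{3.2}$$
where $d,e\notin\{a,b\}$ in the second line. Let $\bar M$ be $M$ in case (N), and the quotient by the relations $p_{ab}=\star\,p_{ba}$ in cases (S) and (A).

The next computation is an instance of the method of Schechtman and Varchenko [SV]. For $\gamma\in H$ and all $a,b$, put
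$$J_{ab}=\int_\gamma\frac{\Phi\,dx\wedge dy}{(x-z_a)(y-z_b)},$$
and define $J_\gamma\in M^*$ by $J_\gamma(p_{ab})=J_{ab}$.

**Lemma 3.2.** *For small $\hbar>0$, the map $\gamma\mapsto J_\gamma$ embeds $\bar H$ in $\bar M^*$. As the marked points move,*
$$dJ_\gamma=\hbar\sum_{a<b}(J_\gamma\circ A_{ab})\,d\log(z_a-z_b).$$

*Proof.* Write $\langle f\rangle=\int_\gamma\Phi f\,dx\wedge dy$. Applying Stokes' theorem to $\partial_x(\Phi/(y-z_b))$ and $\partial_y(\Phi/(x-z_a))$ gives
$$c\Big\langle\frac1{(x-y)(y-z_b)}\Big\rangle=l_1\sum_dJ_{db},\qquad
c\Big\langle\frac1{(x-y)(x-z_a)}\Big\rangle=-l_2\sum_dJ_{ad}.\tag{3.3}$$
Subtracting these with $a=b$ expresses $(c-l_1-l_2)J_{aa}$ in terms of the off-diagonal integrals. So $J_\gamma$ determines the integral over $\gamma$ of $\Phi$ times any logarithmic $2$-form.

For sufficiently small exponents, logarithmic forms span the twisted de Rham cohomology of a hyperplane complement [ESV]. This cohomology is dual to $H$, which proves injectivity. When $l_1=l_2$ we have $J_{s_*\gamma}(p_{ab})=-J_\gamma(p_{ba})$, so $\bar H$ maps into $\bar M^*$.

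Let $a\ne b$. For $d\notin\{a,b\}$, partial fractions give
$$\hbar^{-1}\partial_{z_d}J_{ab}=\frac{l_1(J_{db}-J_{ab})}{z_d-z_a}+\frac{l_2(J_{ad}-J_{ab})}{z_d-z_b}.$$
To compute $\partial_{z_a}J_{ab}$, apply $\partial_{z_a}+\partial_x$ under the integral. This gives
$$\hbar^{-1}\partial_{z_a}J_{ab}=\sum_{d\ne a}\frac{l_1(J_{db}-J_{ab})}{z_a-z_d}+\frac{l_2(J_{aa}-J_{ab})}{z_a-z_b}+c\Big\langle\frac1{(x-y)(x-z_a)(y-z_b)}\Big\rangle.$$
Since $(x-y)-(x-z_a)+(y-z_b)=z_a-z_b$, equations (3.3) show that the last term equals
$$\frac{cJ_{ab}-l_1\sum_dJ_{db}-l_2\sum_dJ_{ad}}{z_a-z_b}.$$
The terms $J_{aa}$ and $J_{bb}$ cancel, and what remains agrees with (3.2). The derivative in $z_b$ is symmetric. Q.E.D.

**Corollary 3.3.** *Suppose that the connection $d-\hbar\sum_{a<b}A_{ab}\,d\log(z_a-z_b)$ on $\bar M$ has scalar monodromy along a pure braid $g$, for every $\hbar\in\mathbb C$. Then $g$ is central.*

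*Proof.* The equation in Lemma 3.2 is dual to this connection with $\hbar$ replaced by $-\hbar$. So $g$ acts on $\bar H$ by a scalar, and Proposition 3.1 applies. Q.E.D.

## 4. Relating Quantum and Homological Representations

### 4.1. The KZ connection

Fix an invariant form on $\mathfrak g$ that is positive on the roots, and let $\Omega\in\mathfrak g\otimes\mathfrak g$ be its dual. In this section $V$ is the irreducible $\mathfrak g$-module with highest weight $\lambda$ and highest vector $v$. The KZ connection on $V^{\otimes n}$ is
$$d-\hbar\sum_{a<b}\Omega_{ab}\,d\log(z_a-z_b).$$

We use the Drinfeld–Kohno theorem [Ko, Dr]. Over $\mathbb C[[\hbar]]$, the monodromy representation of this connection is equivalent to the $R$-matrix representation, with $\log t$ a non-zero multiple of $\hbar$. The equivalence respects the multiplicity space of each irreducible summand. The monodromy is an entire function of $\hbar$. Hence a braid that acts trivially in the $R$-matrix representation has trivial monodromy for every $\hbar\in\mathbb C$. The same holds for acting by a scalar on a given multiplicity space.

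### 4.2. The second level

Put $\lambda_i=(\lambda,\alpha_i)$ and $S=\{i:\lambda_i>0\}$. Grade $\mathfrak g=\bigoplus\mathfrak g_d$ by the sum of the coefficients of the $\alpha_i$ with $i\in S$. Put
$$\mathfrak l=\mathfrak g_0,\qquad\mathfrak u=\bigoplus_{d<0}\mathfrak g_d,\qquad U=\mathfrak g_{-1}=\bigoplus_{i\in S}U_i,$$
where $U_i$ is spanned by the root vectors involving $\alpha_i$. The Lie algebra $\mathfrak u$ is generated by $U$. The module $V=\bigoplus_{d\ge0}V_d$ is graded by *level*, with $V_0=\mathbb Cv$ and $V_1=Uv$.

Let $\Omega^0\in\mathfrak l\otimes\mathfrak l$ be the degree zero part of $\Omega$. It is diagonalisable on $U\otimes U$, preserves each $U_i\otimes U_j$, and commutes with the flip $P$.

Let $\xi^k$ and $e_k$ be dual bases of $U$ and $\mathfrak g_1$. The weight $\lambda$, viewed as a central element of $\mathfrak l$, acts on $U_i$ by $-\lambda_i$. Therefore
$$e_k\,\xi v=\lambda_i(e_k,\xi)\,v\qquad(\xi\in U_i).\tag{4.1}$$
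In particular $V_1\cong U$.

**Definition 4.1.** An *admissible tensor* is a non-zero $\zeta\in U_i\otimes U_j$ with $\Omega^0\zeta=c\zeta$ and $c<0$, such that one of the following holds:

- (N) $i\ne j$;
- (S) $i=j$ and $P\zeta=\zeta$;
- (A) $i=j$, $P\zeta=-\zeta$, and $\operatorname{ord}_2(c/\lambda_i)\le1$.

We then put $l_1=\lambda_i$ and $l_2=\lambda_j$.

For $\vartheta=\sum\xi\otimes\eta\in U\otimes U$, write $\vartheta[a,b]=\sum\xi_{(a)}\eta_{(b)}v^{\otimes n}$. The subscript indicates the tensor factor acted on, and $a=b$ is allowed.

**Proposition 4.2.** *Let $\zeta$ be admissible. Then $p_{ab}\mapsto\zeta[a,b]$ embeds $\bar M$ in $V^{\otimes n}/\mathfrak uV^{\otimes n}$. Under this embedding $\Omega_{ab}-(\lambda,\lambda)$ acts as $A_{ab}$.*

*Proof.* The operators $\Omega_{ab}$ commute with $\mathfrak g$, so they act on the quotient. For $\xi\in U_i$ and $\eta\in U_j$, equation (4.1) gives
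$$\begin{aligned}
(\Omega-(\lambda,\lambda))(\xi v\otimes v)&=l_1(v\otimes\xi v-\xi v\otimes v),\\
(\Omega-(\lambda,\lambda))(\xi v\otimes\eta v)&=\big((\Omega^0-l_1-l_2)(\xi\otimes\eta)\big)(v\otimes v)+l_1\,v\otimes\xi\eta v+l_2\,\eta\xi v\otimes v.
\end{aligned}$$
In the quotient we have
$$\zeta[b,b]=-\sum_{d\ne b}\zeta[d,b],\qquad(P\zeta)[a,a]=-\sum_{d\ne a}\zeta[a,d].$$
Together these give (3.2).

For injectivity, consider $\mu:U\otimes U\to V_2$ given by $\mu(\xi\otimes\eta)=\xi\eta v$. Compose it with the map $V_2\to U\otimes V_1\cong U\otimes U$ given by $w\mapsto\sum_k\xi^k\otimes e_kw$. For $\xi\in U_{i'}$ and $\eta\in U_{j'}$ we have
$$e_k\xi\eta v=[[e_k,\xi],\eta]v+\lambda_{i'}(e_k,\xi)\eta v+\lambda_{j'}(e_k,\eta)\xi v.$$
So the composite is
$$\xi\otimes\eta\longmapsto(\lambda_{i'}-\Omega^0)(\xi\otimes\eta)+\lambda_{j'}\,\eta\otimes\xi.$$
This map commutes with $\Omega^0$, and it is invertible on the $c$-eigenspace. Indeed, for $i'\ne j'$ it is given there by a $2\times2$ matrix of determinant $c(c-\lambda_{i'}-\lambda_{j'})>0$. For $i'=j'$ its eigenvalues are $\lambda_{i'}-c\pm\lambda_{i'}>0$. Hence elements of $\ker\mu$ have no component in the $c$-eigenspace.

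The second level of $V^{\otimes n}$ is
$$\bigoplus_{a<b}U\otimes U\ \oplus\ \bigoplus_aV_2.$$
Its intersection with $\mathfrak uV^{\otimes n}$ consists of the sums $\sum_{a,b}\vartheta_b[a,b]$ with $\vartheta_b\in U\otimes U$. Suppose that $\sum_{a\ne b}x_{ab}\,\zeta[a,b]$ equals such a sum.

The components in the copies of $V_2$ give $\mu(\vartheta_b)=0$ for all $b$. The other components give
$$x_{ab}\zeta+x_{ba}P\zeta=\vartheta_b+P\vartheta_a.$$
Projecting to the $c$-eigenspace yields $x_{ab}\zeta+x_{ba}P\zeta=0$. This says precisely that $\sum x_{ab}p_{ab}=0$ in $\bar M$. Q.E.D.

### 4.3. Existence of admissible tensors

**Lemma 4.3.** *An admissible tensor exists unless $(\mathfrak g,\lambda)$ is excluded in Theorem A.*

*Proof.* Give $U$ a Hermitian inner product invariant under the compact form of $\mathfrak l$. Then $\Omega^0$ is self-adjoint on $U\otimes U$. Let $f_\beta\in U$ be a unit root vector of weight $-\beta$. The diagonal entry of $\Omega^0$ at $f_\beta\otimes f_{\beta'}$ is $(\beta,\beta')$. If $\beta\ne\beta'$, the entry between $f_\beta\otimes f_{\beta'}$ and its flip vanishes unless $\beta-\beta'$ is a root.

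*Suppose that $|S|\ge2$.* Choose $i\ne j$ in $S$ joined by a path in the Dynkin diagram whose interior avoids $S$. Let $\beta$ be the sum of the simple roots on the path other than $\alpha_j$. Then $f_\beta\in U_i$ and $(\beta,\alpha_j)<0$. So $\Omega^0$ has a negative eigenvalue on $U_i\otimes U_j$, and we are in case (N).

*Suppose that $\lambda=m\omega_i$.* We may pass to any connected subdiagram containing $i$. The part of $U\otimes U$ with weights supported on it is stable under $\Omega^0$, which acts there as the corresponding operator for the subdiagram. Ratios $c/\lambda_i$ do not depend on the scaling of the form. We use four configurations.

(a) The node $i$ is the vector node of $\mathfrak{so}_N$, with $N\ge5$. Then $U=\mathbb C^{N-2}$. In the standard orthonormal coordinates, the centre of $\mathfrak l$ contributes $1$ to $\Omega^0$. On the invariant symmetric tensor, the rest contributes $-(N-3)$, which is minus the Casimir eigenvalue of $U$. So $c=4-N<0$, and we are in case (S).

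(b) The node $i$ is the vector node of $\mathfrak{sp}_{2k}$, with $k\ge2$. Then $U=\mathbb C^{2k-2}$. The invariant antisymmetric tensor has $c=1-(2k-1)=2-2k$, and $\lambda_i=m$. We are in case (A) when $\operatorname{ord}_2(k-1)\le\operatorname{ord}_2(m)$. This always holds for $k=2$.

(c) There are root vectors $f_\beta,f_{\beta'}\in U$ with $(\beta,\beta')<0$ and $\beta-\beta'$ not a root. Then $\Omega^0$ has a negative eigenvalue on $\operatorname{Sym}^2U$, and we are in case (S). For node $4$ of $F_4$, take $\frac12(1,1,1,1)$ and $\frac12(1,-1,-1,-1)$. For node $2$ of $G_2$, take $\alpha_2$ and $\alpha_2+3\alpha_1$.

(d) The node $i$ is node $1$ of $G_2$. Take $(\alpha_1,\alpha_1)=2$, so that $(\alpha_2,\alpha_2)=6$ and $\lambda_1=m$. Here $\dim U=2$. The operator $\Omega^0$ acts by $2$ on $\operatorname{Sym}^2U$ and by $2-6=-4$ on $\Lambda^2U$. We are in case (A) when $m$ is even.

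It remains to check that these configurations cover every node that is not excluded.

- In simply-laced types, a node with two neighbours is the vector node of $A_3=\mathfrak{so}_6$.
- An end node in type $D$ or $E$ is the vector node of a subdiagram of type $D$.
- In type $B_k$, nodes $1,\dots,k-1$ fall under (a), and node $k$ under (b) for $\mathfrak{sp}_4$.
- In type $C_k$, nodes $2,\dots,k-2$ and $k$ fall under (a), and nodes $1$ and $k-1$ under (b).
- In type $F_4$, nodes $1,2$ fall under (a), node $3$ under (b) for $\mathfrak{sp}_4$, and node $4$ under (c).
- Type $G_2$ is covered by (c) and (d). Q.E.D.

## 5. Main Theorem

**Theorem 5.1.** *Outside the three families listed in Theorem A, the group $\mathrm{Br}_n$ acts faithfully on $V(\lambda)^{\otimes n}$ for every $n\ge2$.*

*Proof.* Let $g$ lie in the kernel. Its KZ monodromy is trivial for every $\hbar$. At $\hbar=0$ the monodromy permutes the tensor factors, so $g$ is pure.

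On the line $\mathbb Cv^{\otimes n}$ each generator acts by $e^{\pi\sqrt{-1}\,\hbar(\lambda,\lambda)}$. So $g$ has exponent sum zero, which settles $n=2$.

For $n\ge3$, Lemma 4.3 and Proposition 4.2 exhibit $\bar M$ as a subquotient of $V^{\otimes n}$. On it the KZ connection differs from that of Corollary 3.3 by a scalar connection. Hence $g$ is central. The centre is generated by the full twist, whose exponent sum is non-zero. Therefore $g=1$. Q.E.D.

We need one case in a sharper form.

**Proposition 5.2.** *Let $\mathfrak g=\mathfrak{sl}_4$ and $n\ge3$. A braid that acts by a scalar on the multiplicity space of $V((n-2)\omega_2)$ in $V(\omega_2)^{\otimes n}$ is central.*

*Proof.* Take $\zeta$ from configuration (a) with $N=6$. The vectors $\zeta[a,b]$ are invariant under $[\mathfrak l,\mathfrak l]$ and have weight $(n-2)\omega_2$. The $\mathfrak u$-coinvariants of an irreducible $\mathfrak g$-module form the irreducible $\mathfrak l$-module with the same highest weight. So $\bar M$ lies in the stated multiplicity space.

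At $\hbar=0$, the space $\bar M$ is the permutation module on two-element subsets of $\{1,\dots,n\}$. A braid acting by a scalar is therefore pure, and Corollary 3.3 applies. Q.E.D.

**Corollary 5.3.** *The composite $\mathrm{Br}_n\to\mathrm{Br}_{2n}\to H_{2n}(t)^\times$, in which the first map doubles each strand, is injective.*

*Proof.* A braid in the kernel has exponent sum zero, as a one-dimensional representation of the Hecke algebra shows. After rescaling the generators, $\mathrm{Br}_{2n}$ acts on the $U_t(\mathfrak{sl}_4)$-module $(\mathbb C^4)^{\otimes2n}$ through the Hecke algebra [Jim]. A doubled braid acts on the summand $(\Lambda^2\mathbb C^4)^{\otimes n}$ by the $R$-matrix representation of $V(\omega_2)$. Now apply Theorem 5.1. Q.E.D.

## 6. Braid Operators in the Fock Space Representation

### 6.1. The operators

Let $\Gamma$ be a finite simple graph with Cartan matrix $(C_{ij})$. We work over $\mathbb Q(t^{1/2})$ and put $[r]=(t^r-t^{-r})/(t-t^{-1})$. The Heisenberg algebra has generators $h_i(r)$, for $r\neq 0$, with
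$$[h_i(r),h_j(s)]=\delta_{r,-s}\,[rC_{ij}][r]/r.$$
Its Fock space $\mathcal F=\bigoplus_m\mathcal F^m$ is the polynomial ring in the $h_i(-r)$ for $r>0$, where $h_i(-r)$ has degree $r$. Put
$$P_i(z)=\exp\sum_{r>0}\frac{h_i(-r)z^r}{[r]}=\sum_mp_i^{(m)}z^m,\qquad
Q_i(z)=\exp\sum_{r>0}\frac{h_i(r)z^r}{[r]}=\sum_mq_i^{(m)}z^m.$$
For a partition $\lambda$, define $p_i^\lambda$ and $q_i^\lambda$ by the Jacobi–Trudi formula. Then
$$Q_i(w)P_i(z)=\frac{P_i(z)Q_i(w)}{(1-tzw)(1-t^{-1}zw)}.$$
For adjacent $i,j$ the corresponding factor is $1-zw$. The first presentation in [Nge, §3.3] has $1+zw$ instead. For bipartite $\Gamma$ the two agree after changing the sign of $z$ at alternate vertices, which does not affect the operators below.

For $\lambda=(\alpha_1,\dots,\alpha_r\,|\,\beta_1,\dots,\beta_r)$ in Frobenius notation, put $d_\lambda=r+\sum_k(\alpha_k-\beta_k)$, and let $\lambda'$ be the transpose. The operators of [Nge, §3.5], attributed there to Licata, are
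$$\varsigma_i=\sum_\lambda(-t)^{-d_\lambda}\,p_i^\lambda\,q_i^{\lambda'}.$$

**Theorem 6.1.** *The operators $\varsigma_i$ are invertible and define a degree-preserving action of the Artin group of $\Gamma$ on $\mathcal F$.*

*Proof.* We identify them with Lusztig's operators, as [Nge] and [CL] suggest. In this paragraph $\alpha_i$ denotes a simple root.

Let $\mathcal V=\bigoplus_\gamma\mathcal Fe^\gamma$, summed over the root lattice, with $e^{\alpha_i}e^{\alpha_j}=(-1)^{C_{ij}}e^{\alpha_j}e^{\alpha_i}$. Let $z^{\alpha_i}$ act on $\mathcal Fe^\gamma$ by $z^{(\alpha_i,\gamma)}$. By [FJ, Jin], the constant terms $E_i$ and $F_i$ of
$$P_i(t^{-1/2}z)\,Q_i(t^{-1/2}z^{-1})^{-1}e^{\alpha_i}z^{\alpha_i+1},\qquad
P_i(t^{1/2}z)^{-1}Q_i(t^{1/2}z^{-1})\,e^{-\alpha_i}z^{-\alpha_i+1},$$
together with $K_i=t^{\alpha_i}$, define an action of the quantum group of $\Gamma$. This action preserves the degree $\deg(fe^\gamma)=\deg f+(\gamma,\gamma)/2$, so it is integrable. Lusztig's operators $T''_{i,-1}$ therefore satisfy the braid relations on $\mathcal V$ [Lu, 39.4.3].

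On the zero weight space of the $(2m+1)$-dimensional $U_t(\mathfrak{sl}_2)$-module, $T''_{i,-1}$ acts by $(-1)^mt^{-m(m+1)}$ [Lu, 5.2.2]. By the quantum Vandermonde identity, this scalar equals
$$\sum_r(-t)^{-r}\begin{bmatrix}m+r\\r\end{bmatrix}\begin{bmatrix}m\\r\end{bmatrix}.$$
Hence, on $\mathcal F=\mathcal Fe^0$,
$$T''_{i,-1}=\sum_r(-t)^{-r}F_i^{(r)}E_i^{(r)}.\tag{6.1}$$

We now drop the index $i$. Use variables $z_1,\dots,z_r$ for $E^r$ and $w_1,\dots,w_r$ for $F^r$, and put $x_a=t^{-1/2}z_a$ and $y_b=t^{1/2}w_b$. Normal order the product and symmetrise using
$$\sum_{\sigma\in S_r}\sigma\prod_{a<b}\frac{z_a-t^{\mp2}z_b}{z_a-z_b}=t^{\mp\binom r2}[r]!.$$
This shows that $r!^2F^{(r)}E^{(r)}$ is the constant term of
$$\frac{\Delta(z)^2\Delta(w)^2\prod_az_aw_a}{\prod_{a,b}(w_b-tz_a)(w_b-t^{-1}z_a)}\ \prod_a\frac{P(x_a)}{P(y_a)}\ \prod_a\frac{Q(t/y_a)}{Q(1/(tx_a))},$$
expanded in the region $|z|\ll|w|$. Here $\Delta$ is the Vandermonde product.

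By Cauchy's determinant identity, this expression is $\det G(x_a,y_b)\cdot\det G'(x_a,y_b)$, where
$$G=\frac{P(x)}{(x-y)P(y)},\qquad G'=\frac{Q(t/y)}{\big(t/y-1/(tx)\big)\,Q(1/(tx))}.$$
We use the hook expansion [Ma, I.3]
$$\frac{P(x)}{P(y)}=1+(x-y)\sum_{\alpha,\beta\ge0}p^{(\alpha|\beta)}x^\alpha(-y)^\beta$$
and its analogue for $Q$. Write $G=\sum G_{\alpha\beta}x^\alpha y^\beta$ and $G'=\sum G'_{\alpha\beta}x^{-\alpha}y^{-\beta}$. Then $G_{\alpha\beta}=0$ for $\alpha<0$, and $G'_{\alpha\beta}=0$ for $\beta<0$. For $\alpha,\beta\ge0$,
$$G_{\alpha\beta}=(-1)^\beta p^{(\alpha|\beta)},\qquad G'_{\alpha\beta}=(-1)^\alpha t^{\beta-\alpha}q^{(\beta|\alpha)}.$$

The constant term is $r!^2$ times the sum of the products of corresponding $r\times r$ minors of these two matrices. Only minors with non-negative indices contribute. Giambelli's formula now gives
$$F^{(r)}E^{(r)}=\sum_\lambda(-t)^{r-d_\lambda}p^\lambda q^{\lambda'},$$
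summed over partitions with Durfee square of side $r$. By (6.1), $T''_{i,-1}=\varsigma_i$. Q.E.D.

Replacing $(-t)^{-r}$ by $(-t)^r$ in (6.1) gives $\varsigma_i^{-1}=\sum_\lambda(-t)^{d_{\lambda'}}p_i^\lambda q_i^{\lambda'}$. This corrects the inverse proposed in [Nge].

### 6.2. Faithfulness in degree four

**Theorem 6.2.** *For $\Gamma=A_{n-1}$, the group $\mathrm{Br}_n$ acts faithfully on $\mathcal F^4$. For $\Gamma=A_{2n-1}$, the operators $\varsigma_n$ and $\varsigma_{n-j}\varsigma_{n+j}$, with $1\le j<n$, define a faithful action of the type $B_n$ Artin group on $\mathcal F^4$.*

*Proof.* Let $\theta$ be the highest root. The vector $e^{2\theta}\in\mathcal V$ has degree four. Every vector of weight $2\theta+\alpha_i$ has larger degree, so $e^{2\theta}$ is a highest weight vector. Thus $\mathcal F^4$ contains the zero weight space of the $U_t(\mathfrak{sl}_n)$-module $V(2\theta)$.

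The eigenvalues of $\varsigma_i$ on $\mathcal F^4$ have the form $(-1)^mt^{-m(m+1)}$, and $m=2$ occurs. Taking determinants shows that a braid in the kernel has exponent sum zero. This settles $n=2$.

For $n\ge3$ we use quantum skew Howe duality [CKM, §§4, 6]. It identifies the multiplicity space of a partition $\mu$ in $(\Lambda^2\mathbb C^4)^{\otimes n}$ with the weight $(2,\dots,2)$ space of the $U_t(\mathfrak{gl}_n)$-module of highest weight $\mu'$. Under this identification, the $R$-matrices become Lusztig's operators up to scalars and the choice of $t^{\pm1}$.

Take $\mu=(n-1,n-1,1,1)$, which is $(n-2)\omega_2$ for $\mathfrak{sl}_4$. Then $\mu'=(4,2^{n-2},0)$, which is $2\theta$ for $\mathfrak{sl}_n$. By Proposition 5.2, a braid in the kernel is central. It has exponent sum zero, so it is trivial.

The type $B$ statement follows because folding embeds the type $B_n$ Artin group in $\mathrm{Br}_{2n}$; see [BH] and [Nge, §1.2]. Q.E.D.

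**Remark 6.3.** Vectors of weight $2\alpha_i$ have degree at least four. So $(\varsigma_i-1)(\varsigma_i+t^{-2})=0$ in degrees at most three. Faithfulness in a lower degree would therefore answer Jones's question. We have not addressed the two conjectures on crossingless matchings in [Nge, §3.6].

**Question 6.4.** Does the Artin group of every finite simple graph act faithfully on $\mathcal F^4$?
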